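\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\cB}{{\cal B}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\bG}{\bar G}

\title{Scale without conformal invariance\\ on complete Riemannian target spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We deform the product of the $SL(2,\mathbb R)/U(1)$ coset CFT with the Euclidean Schwarzschild $\sigma$-model. In every target space dimension $D\geqslant6$ we obtain $\sigma$-models that are scale invariant but not conformally invariant. Earlier examples, including the deformed coset of Itsios and Siampos, have indefinite or singular target spaces. Ours are positive definite and geodesically complete, with bounded curvature. We prove that no dilaton makes them conformal, even on a small open set. Scale invariance extends to all loop orders, and each correction is bounded over the whole target space. Completeness therefore cannot replace compactness in the theorem that scale invariant unitary $\sigma$-models are conformal. In geometric terms, we construct complete steady Ricci solitons that are not gradient.
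\end{abstract}

\tableofcontents

\section{Introduction}

A fixed point of the renormalisation group is scale invariant, and one usually expects it to be conformal too. For a two-dimensional $\sigma$-model with target space metric $G$ and no antisymmetric field, this expectation is a statement about geometry \cite{Friedan,HT}. At one loop, scale invariance asks for a vector field $\xi$ with
\begin{equation}\label{scale}
R_{\mu\nu}+\nabla_\mu\xi_\nu+\nabla_\nu\xi_\mu=0\,,
\end{equation}
so that $G$ is a steady Ricci soliton. Conformal invariance asks for a dilaton $\Phi$ with
\begin{equation}\label{conf}
R_{\mu\nu}+2\nabla_\mu\nabla_\nu\Phi=0\,,
\end{equation}
in which case the soliton is called gradient. Since $\xi$ is fixed only up to a Killing vector, exhibiting a $\xi$ with non-zero curl is not enough to exclude \eqref{conf}.

Polchinski \cite{Pol}, building on \cite{Zam}, showed that scale invariance implies conformal invariance in unitary theories with a discrete spectrum of dimensions. Papadopoulos and Witten \cite{PW} adapted Perelman's method \cite{Per} to prove this to all loop orders for compact Riemannian target spaces. Without these hypotheses there are counterexamples. Itsios, Sfetsos and Siampos \cite{ISS} found integrable Kerr--Schild deformations of orthogonal coset CFTs that are scale invariant at one loop. They reported a two-loop check in the simplest case. Itsios and Siampos \cite{IS} then derived a one-loop example that is not of Kerr--Schild type, from the $\lambda$-deformed $SU(2,1)_{-k}/U(2)_{-k}$ coset. These target spaces have one and two timelike directions respectively, so the models are not unitary. Positive definite examples appear in \cite{PW}, but they are singular and incomplete. This led to the suggestion that completeness might serve in place of compactness. It was made in \cite{PW} for models with extended supersymmetry, and was phrased for general $\sigma$-models in \cite{Pap}.

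Here we construct examples that are positive definite, non-singular and scale invariant to all orders. For every $D\geqslant6$ we find metrics $G_\lambda$ and vector fields $\xi_\lambda$ on $M=\mathbb R^4\times S^{D-4}$, defined for $|\lambda|<\lambda_0$, with the following properties.
\begin{itemize}
\item[\bf (A)] \emph{$G_\lambda$ is a complete, real-analytic Riemannian metric, and $(G_\lambda,\xi_\lambda)$ solves \eqref{scale}. The curvature, the vector $\xi_\lambda$ and all their covariant derivatives are bounded.}
\item[\bf (B)] \emph{For $\lambda\neq0$, equation \eqref{conf} has no solution $\Phi$ on any non-empty open subset of $M$.}
\item[\bf (C)] \emph{$(G_\lambda,\xi_\lambda)$ is the leading term of a formal loop expansion that solves the scale invariance condition to all orders. Every coefficient is bounded on $M$, as are its derivatives. This holds for both the bosonic and the $(1,1)$ supersymmetric model.}
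\end{itemize}
Statements (A) and (B) also concern Ricci flow. Complete shrinking solitons with bounded curvature are gradient \cite{Naber,CZ}, while complete expanding ones need not be \cite{BD,Lott}. We know of no earlier complete Riemannian steady soliton that is not gradient. Unlike the metrics of \cite{ISS,IS}, ours are not known in closed form beyond first order in $\lambda$, and we do not claim that they are integrable.

We borrow from \cite{ISS,IS} the idea of perturbing a conformal model by an operator charged under an isometry, so that the isometry undoes the running of the coupling. There the anomalous dimension is real and the isometry is a boost. We use a rotation, which calls for an \emph{imaginary} anomalous dimension. No normalisable perturbation of a unitary model has one, but a bounded perturbation can. We obtain it by multiplying the negative mode of the Schwarzschild metric \cite{GPY} by a coset wavefunction \cite{DVV} of complex spin. The same negative mode, multiplied by a plane wave, underlies the Gregory--Laflamme instability \cite{GL}. The Schwarzschild metric also enters the recent construction of unstable expanding solitons in \cite{DOS}.

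Section~\ref{sec:model} introduces the background and its first-order deformation. Section~\ref{sec:linear} shows that the linearised equation has no obstructions. We prove (A) and (B) in Section~\ref{sec:scale} and (C) in Section~\ref{sec:loops}, and list open questions in Section~\ref{sec:end}. Appendix~\ref{app} derives two properties of the Schwarzschild Lichnerowicz operator.

\section{The model on $SL(2,\mathbb R)/U(1)\times$ Schwarzschild}\label{sec:model}

We write the target space metric as $2k\,G$, so that $1/k$ counts loops. Throughout, $\Delta=\nabla^\mu\nabla_\mu$ and $(\Rm\,h)_{\mu\nu}=R_{\mu\alpha\nu\beta}h^{\alpha\beta}$.

\subsection{Basics of the two factors}

The target space of the coset is the cigar $C\cong\mathbb R^2$ \cite{Witten}. With
\begin{equation}
c=\cosh r\,,\qquad t=\tanh r\,,\qquad w=c^{-2}\,,\qquad z=\sinh r\,e^{i\theta}\,,
\end{equation}
its metric and dilaton are
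\begin{equation}
g_C=dr^2+t^2d\theta^2=\frac{|dz|^2}{1+|z|^2}\,,\qquad \Phi_0=-\ln c\,.
\end{equation}
They obey $\Ric(g_C)=2w\,g_C=-2\nabla\nabla\Phi_0$.

The second factor is the Ricci-flat Schwarzschild--Tangherlini space $N\cong\mathbb R^2\times S^m$, with $m=D-4\geqslant2$:
\begin{equation}
g_N=V d\tau^2+\frac{d\rho^2}{V}+\rho^2d\Omega_m^2\,,\qquad V=1-\Big(\frac{\rho_0}{\rho}\Big)^{m-1},\qquad \tau\sim\tau+\frac{4\pi\rho_0}{m-1}\,.
\end{equation}
We fix $0<\rho_0\leqslant\frac12$. The background is $M=C\times N$ with $\bG=g_C+g_N$. It is simply connected, has bounded geometry and solves \eqref{conf}. All our deformations are invariant under the group $O(2)\times O(m+1)$ acting on $N$, and all function spaces below consist of invariant tensors. No symmetry is imposed on $C$.

Let $\Lambda=\Delta_N+2\,\Rm$ act on symmetric tensors on $N$. This is minus the Lichnerowicz operator. The curvature of $N$ decays, so the positive $L^2$ spectrum of $\Lambda$ consists of eigenvalues $\kappa_1\geqslant\kappa_2\geqslant\dots$ of finite multiplicity, which can accumulate only at zero. The corresponding real eigentensors $\Theta_j$ decay exponentially. Appendix~\ref{app} gives a variational proof that
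\begin{equation}\label{kappa}
\kappa_1\geqslant\frac{7}{10\rho_0^2}>2\,.
\end{equation}
As $N$ is Ricci flat, the trace and the divergence of $\Theta_j$ are $L^2$ solutions of $\Delta_Nv=\kappa_jv$, and so they vanish. The linearised Ricci tensor of $N$ therefore satisfies
\begin{equation}\label{dRic}
\delta\Ric(\Theta_1)=-\tfrac12\kappa_1\Theta_1\,.
\end{equation}

\subsubsection*{RG flow equations}

We fix the diffeomorphisms as in \cite{DeTurck,HKW}. For a real constant $\omega$, define
\begin{equation}
X=2t\,\partial_r+\omega\,\partial_\theta\,,\qquad W^\mu(G)=G^{\alpha\beta}\big(\Gamma^\mu_{\alpha\beta}(G)-\Gamma^\mu_{\alpha\beta}(\bG)\big)\,,
\end{equation}
\begin{equation}\label{E}
\cE(G)=-2\,\Ric(G)+\cL_{X+W(G)}\,G\,.
\end{equation}
Any solution of $\cE(G)=0$ solves \eqref{scale} with
\begin{equation}\label{xi}
\xi=-\tfrac12\big(X+W(G)\big)\,.
\end{equation}
We do not need $W$ to vanish. The operator \eqref{E} has the standard quasilinear elliptic form
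\begin{equation}\label{quasi}
\cE(G)=G^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta G+\cL_XG+Q\,,
\end{equation}
where $Q$ is polynomial in $G$, $G^{-1}$, $\bar\nabla G$ and the curvature of $\bG$. The vector $X$ is bounded with all its derivatives.

Since $\partial_\theta$ is a Killing vector, $\cE(\bG)=0$ for every $\omega$. When we linearise at $\bG$, the Ricci terms of the Lichnerowicz operator cancel the Hessian terms in $\cL_Xh$. What remains is
\begin{equation}\label{D}
\cD h=(A+\Delta_N+2\,\Rm+\omega\,\cL_{\partial_\theta})\,h\,,\qquad A=\Delta_C+2t\,\nabla_r\,.
\end{equation}
From $|\nabla\ln c|^2=1-w$ and $\Delta_C\ln c=2w$ we get, on tensors of any rank,
\begin{equation}\label{conj}
c\,A\,c^{-1}=\Delta_C-1-w\,.
\end{equation}

\subsection{Deforming the product}

On a tensor $\psi(r)e^{in\theta}\,\Theta_j$, the operator $\cD$ acts by
\begin{equation}\label{ode}
\psi\ \longmapsto\ \psi''+2\coth(2r)\,\psi'+\big(\kappa_j+in\omega-n^2\coth^2r\big)\psi\,.
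\end{equation}
At large $r$ the coefficients approach constants exponentially fast. The limiting operator annihilates $e^{-\alpha_\pm r}$, where
\begin{equation}\label{alpha}
\alpha_\pm=1\pm\sqrt{1+n^2-\kappa_j-in\omega}\,.
\end{equation}
We call a pair $(n,j)$ \emph{oscillatory} if $\kappa_j\geqslant1+n^2$. There are finitely many such pairs, and for each of them $\re\alpha_\pm\to1$ as $\omega\to0$. For small $\omega$, all zero modes of \eqref{ode} in these sectors decay.

By \eqref{kappa}, the pair $(1,1)$ is oscillatory. Its zero mode that is regular at the tip gives our deformation:
\begin{equation}\label{h1}
h_*=\re\big(\psi\,e^{i\theta}\big)\,\Theta_1\,,\qquad
\psi=\sinh r\;{}_2F_1\Big(\frac{1+\alpha_+}{2},\frac{1+\alpha_-}{2};2;-\sinh^2r\Big)\,.
\end{equation}
This tensor is real and smooth, decays in all directions for small $\omega$, and solves $\cD h_*=0$.

\section{The linearised problem}\label{sec:linear}

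To promote $h_*$ to an exact solution we need spaces on which the linearised operator is onto.

\subsection{Function spaces}

For $0<\delta<1$, to be fixed below, let
\begin{equation}
\cH^s=\big\{h:\ \rho\,c^{\delta}h\in H^s(M,\bG)\big\}\,,\qquad \cH^\infty=\bigcap_s\cH^s\,,
\end{equation}
where $H^s$ is the Sobolev space of symmetric tensors with $s$ derivatives in $L^2$. The weight is bounded below, its logarithm has bounded derivatives, and $\bG$ has bounded geometry. Two standard facts follow.

First, for $s>D/2$, multiplication by an element of $H^s$, or by a tensor with $s$ bounded derivatives, is bounded on $\cH^s$. Second, let $P$ be a uniformly elliptic second-order operator whose coefficients are bounded with all derivatives. Then
\begin{equation}\label{reg}
h\in\cH^0\,,\quad Ph\in\cH^s\qquad\Longrightarrow\qquad h\in\cH^{s+2}\,.
\end{equation}
The same facts hold on $N$ with the weight $\rho$.

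\subsection{Moving the tip of the cigar}

The position of the tip is a massless field on $N$. It decays too slowly to belong to $\cH^s$, so we treat it exactly.

For a constant $\chi<1$, the dilation $T_\chi:z\mapsto z/\sqrt{1-\chi}$ preserves $X$ and gives
\begin{equation}
T_\chi^*g_C=e^{2\varphi}g_C\,,\qquad \varphi=-\tfrac12\ln(1-\chi w)\,.
\end{equation}
Now let $\chi$ be a function on $N$, and set $G_\chi=e^{2\varphi}g_C+g_N$. Use indices $a,b$ on $C$ and $i,j$ on $N$. Then $W^a=0$, $W^i=-2\nabla^i\varphi$ and
\begin{equation}\label{twisted}
\begin{gathered}
R_{ab}=R^{(2)}_{ab}-\big(\Delta_N\varphi+2|\nabla_N\varphi|^2\big)G_{ab}\,,\qquad R_{ai}=-\partial_a\partial_i\varphi\,,\\
R_{ij}=-2\big(\nabla_i\nabla_j\varphi+\partial_i\varphi\,\partial_j\varphi\big)\,,
\end{gathered}
\end{equation}
where $R^{(2)}_{ab}$ is the Ricci tensor of the fibre. In \eqref{E} the term $-2R^{(2)}_{ab}$ cancels $\cL_XG_\chi$. The $ab$, $ai$ and $ij$ components of $\cL_WG_\chi$ are $-4|\nabla_N\varphi|^2G_{ab}$, $-2\partial_a\partial_i\varphi$ and $-4\nabla_i\nabla_j\varphi$. Adding these up,
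\begin{equation}\label{Echi}
\cE(G_\chi)=\left(\frac{w\,\Delta_N\chi}{(1-\chi w)^2}+\frac{w^2|d\chi|^2}{(1-\chi w)^3}\right)g_C+\frac{w^2\,d\chi\otimes d\chi}{(1-\chi w)^2}\,.
\end{equation}

We parametrise $\chi$ by its source. Let $\cX$ be the Hilbert space of functions $\eta(\rho)$ with $\rho\,\eta\in L^2(N)$. Smooth $\eta$ with the heat kernel, $\hat\eta=e^{\Delta_N}\eta$, so that $\rho\,\hat\eta\in H^l(N)$ for all $l$. Define $\chi=\chi[\eta]$ by
\begin{equation}
\rho^mV\chi'=I(\rho):=\int_{\rho_0}^\rho\hat\eta(x)\,x^m dx\,,\qquad \chi(\infty)=0\,.
\end{equation}
This is a smooth solution of $\Delta_N\chi=\hat\eta$. For every $l$ it satisfies
\begin{equation}\label{chi}
\|\chi\|_{\infty}+\|\rho\,d\chi\|_\infty+\|d\chi\|_{H^l}+\|\rho\,\nabla\nabla\chi\|_{H^l}\leqslant K_l\,\|\eta\|_\cX\,.
\end{equation}
Indeed, on compact sets the bounds follow from the smoothness of $\hat\eta$. At large $\rho$, the Cauchy--Schwarz inequality gives $|\chi'|\lesssim\rho^{-(m+1)/2}\|\eta\|_\cX$, which controls the first two terms. Hardy's inequality
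\begin{equation}
\int I^2\rho^{-m}d\rho\leqslant\frac4{(m-1)^2}\int\hat\eta^2\rho^{m+2}d\rho
\end{equation}
gives $d\chi\in L^2$. A radial function obeys $|\nabla\nabla\chi|\lesssim|\Delta_N\chi|+|\chi'|/\rho$, so $\rho\,\nabla\nabla\chi\in L^2$. Higher derivatives follow from elliptic estimates for $\Lambda\nabla\nabla\chi=\nabla\nabla\hat\eta$.

By \eqref{chi}, $\rho\,d\chi\otimes d\chi$ lies in every $H^l(N)$, and hence $\cE(G_\chi)\in\cH^\infty$. Fix $s=D+4$, and on a small ball $\cB\subset\cX\times\cH^{s+2}$ about the origin define
\begin{equation}\label{F}
F(\eta,h)=\cE\big(G_{\chi[\eta]}+h\big)\,.
\end{equation}
By \eqref{quasi}, each term of $\cE(G_\chi+h)-\cE(G_\chi)$ contains a factor $h$, $\bar\nabla h$ or $\bar\nabla\bar\nabla h$. The other factors are multipliers of $\cH^s$ that depend smoothly on $(\eta,h)$. Together with \eqref{Echi}, this shows that $F:\cB\to\cH^s$ is smooth. Moreover $F(0,0)=0$ and
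\begin{equation}\label{dF}
dF_0(\eta,h)=\hat\eta\,w\,g_C+\cD h\,.
\end{equation}

\subsection{Solving the linearised equation}

We now show that \emph{there are $\delta<1$ and $\omega_0>0$ such that, for $|\omega|<\omega_0$, the map $dF_0$ is onto $\cH^s$ and $h_*\in\cH^\infty$.} By \eqref{reg} it suffices to find solutions with $h\in\cH^2$. We may work with complex tensors and take real parts at the end.

Conjugate $\cD$ by the weight $(1+\varepsilon\rho)\,c^\delta$, with $\varepsilon\geqslant0$. The resulting operator $H^2\to L^2$ depends continuously in norm on $(\delta,\omega,\varepsilon)$. For any $\varepsilon>0$ this weight is equivalent to that of $\cH^s$. Invertibility and surjectivity are open conditions, so it is enough to establish them at $\varepsilon=0$. At the reference point $(\delta,\omega,\varepsilon)=(1,0,0)$ the operator is self-adjoint, by \eqref{conj}. It preserves the three classes of tensors considered below, for all values of the parameters.

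\subsubsection*{Mixed tensors and traceless tensors on $C$}

On these, $2\,\Rm$ equals $0$ and $-4w$ respectively. By \eqref{conj}, $\cD\leqslant-1$ at the reference point. So $\cD$ is invertible there and at all nearby values of the parameters.

\subsubsection*{Tensors $u\,g_C$}

Here $\cD u=(A+4w+\Delta_N+\omega\partial_\theta)u$. The operator
\begin{equation}\label{FP}
(A+4w)\,u=\nabla^a\big(w\,\nabla_a(c^2u)\big)
\end{equation}
annihilates $w$ and is a total divergence. Hence the projector $\Pi u=w\int_Cu\,/\int_Cw$ satisfies $\Pi\cD=\cD\Pi=\Delta_N\Pi$.

Conjugated by $c$, the operator \eqref{FP} becomes $\Delta_C-1+3w$. Its essential spectrum lies in $(-\infty,-1]$, and it has the positive $L^2$ zero mode $1/c$. Zero is therefore its highest eigenvalue, and this eigenvalue is simple and isolated. It follows that $\cD-\Pi$ is bounded above by a negative constant at the reference point. The conjugate of $\Pi$ is also continuous in the parameters, so $\cD-\Pi$ is invertible nearby.

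If $\Pi f=0$, then $u=(\cD-\Pi)^{-1}f$ has $\Pi u=0$ and solves $\cD u=f$. The remaining sources are $f=\eta\,w$ with $\eta\in\cX$. For these, put $v=-\int_0^1e^{x\Delta_N}\eta\,dx$. Then $\Delta_Nv=\eta-\hat\eta$ and $\rho\,v\in H^2(N)$, and \eqref{dF} gives
\begin{equation}
dF_0\big(\eta,\,v\,w\,g_C\big)=\eta\,w\,g_C\,.
\end{equation}

\subsubsection*{Tensors with both indices on $N$}

Here $\cD=A+\Lambda+\omega\partial_\theta$. At $\varepsilon=0$ it preserves each oscillatory sector, as well as the orthogonal complement of these sectors.

On the $n$-th Fourier mode, \eqref{conj} gives $cAc^{-1}\leqslant-1-n^2$, because $t\leqslant1$. On the complement we have $\Lambda\leqslant1+n^2-\gamma$ with $\gamma>0$ independent of $n$, because only finitely many $\kappa_j$ exceed $\frac12$. So $\cD$ is invertible on the complement for $(\delta,\omega)$ near $(1,0)$.

We now fix $\delta<1$, close enough to $1$ that all the preceding statements hold for small $\omega$. We pick $\delta'\in(\delta,1)$ and take $\omega_0$ so small that, in addition, $\re\alpha_\pm>\delta'$ in every oscillatory sector.

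In such a sector we first solve the equation on a small disc around the tip with Dirichlet boundary conditions. We then continue the solution outwards using the ordinary differential operator \eqref{ode}. Outside the disc, the propagator of $(\psi,\psi')$ from $r'$ to $r\geqslant r'$ is bounded by a constant times $e^{-\delta'(r-r')}$. Variation of constants and Young's inequality show that a source in $e^{-\delta r}L^2$ produces a solution in $e^{-\delta r}H^2$. This completes the proof that $dF_0$ is onto.

The same bound, with the exponential decay of $\Theta_1$, gives $h_*\in\cH^0$. By \eqref{reg}, $h_*\in\cH^\infty$.

\section{A unitary scale invariant $\sigma$-model}\label{sec:scale}

From now on $\omega$ is fixed, with $0<|\omega|<\omega_0$.

\subsubsection*{Scale invariance}

The map $F$ is smooth between Hilbert spaces and $dF_0$ is onto. By the implicit function theorem, its zero set near the origin is a smooth manifold with tangent space $\ker dF_0$. That kernel contains $(0,h_*)$. So there is a smooth curve $(\eta_\lambda,h_\lambda)$ of zeros through the origin with this tangent. The metrics
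\begin{equation}\label{Gl}
G_\lambda:=G_{\chi[\eta_\lambda]}+h_\lambda=\bG+\lambda\,h_*+\cO(\lambda^2)
\end{equation}
solve $\cE(G_\lambda)=0$ exactly. Hence they solve \eqref{scale}, with $\xi_\lambda$ given by \eqref{xi}.

By Sobolev embedding, $G_\lambda$ is a smooth curve in the space of tensors with six bounded continuous derivatives. For small $\lambda$ we thus have $\frac12\bG\leqslant G_\lambda\leqslant2\bG$ everywhere, so $G_\lambda$ is positive definite and complete. Interior Schauder estimates for \eqref{quasi}, on balls of a fixed radius, bound all its derivatives uniformly. The system \eqref{quasi} is elliptic and analytic, so its smooth solutions are real analytic \cite{Morrey}. This proves (A).

Two further properties will be needed in Section~\ref{sec:loops}. The derivative $dF_\lambda$ of $F$ at $(\eta_\lambda,h_\lambda)$ is still onto for small $\lambda$. Also $h_\lambda\in\cH^\infty$. To see this, write the equation as $Ph_\lambda=-\cE(G_\chi)$, where $P$ is the linearisation of $\cE$ averaged along the segment from $G_\chi$ to $G_\lambda$, and apply \eqref{reg}.

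\subsubsection*{Absence of conformal invariance}

We show that (B) holds once $\lambda_0$ is small enough. If it did not, there would be a sequence of non-zero $\lambda_l\to0$ such that each $G_{\lambda_l}$ admits a dilaton $\Phi_l$ on some connected open set. Subtracting \eqref{conf} from \eqref{scale} shows that $Y_l=\xi_{\lambda_l}-\nabla\Phi_l$ is a Killing vector there, with the same curl as $\xi_{\lambda_l}$.

On a simply connected real-analytic Riemannian manifold, a Killing vector on a connected open set extends to the whole manifold \cite{Nomizu}. So $Y_l$ extends to $M$, and by analyticity the two curls agree everywhere. The identity for the second derivative of a Killing vector then says that, for $\lambda=\lambda_l$, the vector $Y=Y_l$ solves
\begin{equation}\label{alg}
R_{\alpha\beta\mu\nu}\,Y^\alpha=\nabla_\beta\nabla_{[\mu}\xi_{\nu]}\,.
\end{equation}

This is an algebraic equation for $Y$. For the metric $\bG$ the map $Y\mapsto R_{\alpha\beta\mu\nu}Y^\alpha$ is injective at every point. Indeed, the curvature operators of $C$ and $N$ are both invertible; see \eqref{sect}.

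Choose a point $(x_0,y_0)\in C\times N$ with $\re(i\psi e^{i\theta})\neq0$ at $x_0$ and $\Theta_1\neq0$ at $y_0$. On a closed ball around it, the map stays injective for all small $\lambda$. Let $Y(\lambda)$ be the pointwise least-squares solution of \eqref{alg} on this ball. It is a smooth curve of $C^3$ vector fields, and $Y(\lambda_l)=Y_l$. Since $\xi_0=\nabla\Phi_0-\frac\omega2\partial_\theta$, we also have $Y(0)=-\frac\omega2\partial_\theta$.

The smooth curve $\cL_{Y(\lambda)}G_\lambda$ vanishes at every $\lambda_l$, so its derivative at $\lambda=0$ vanishes. With $\dot Y=dY/d\lambda|_{\lambda=0}$, this reads
\begin{equation}
\cL_{\dot Y}\bG=\frac\omega2\,\cL_{\partial_\theta}h_*=\frac\omega2\,\re\big(i\psi e^{i\theta}\big)\,\Theta_1\,.
\end{equation}
Restrict this to $\{x_0\}\times N$. The left-hand side becomes the Lie derivative of $g_N$ along the $N$-component of $\dot Y$. The right-hand side is a non-zero constant multiple of $\Theta_1$. So $\Theta_1$ is an infinitesimal diffeomorphism of a Ricci-flat metric near $y_0$, and $\delta\Ric(\Theta_1)=0$ there. This contradicts \eqref{dRic} and proves (B).

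\subsubsection*{The running of $\lambda$}

Rotating \eqref{Gl} in $\theta$ gives a family labelled by a complex $\lambda$, with first-order term $\re(\lambda\psi e^{i\theta})\Theta_1$. The one-loop flow is $2k\,dG/d\ln\mu^2=\Ric+\cL_\xi G$. If we omit the term $-\frac\omega2\partial_\theta$ from $\xi$, it becomes
\begin{equation}
\frac{d\lambda}{d\ln\mu^2}=\frac{i\omega}{4k}\,\lambda\,.
\end{equation}
The corresponding coefficient in \cite{IS} is the real number $3/(2k)$. Here the coupling moves on a circle, which is the recurrent behaviour associated with scale invariance in \cite{FGS}.

There is no conflict with \cite{Pol,PW}, because $M$ is non-compact and the spectrum is continuous. The tensor $h_*$ is not normalisable in the measure $e^{-2\Phi_0}\sqrt{\bG}$. If it were, the self-adjoint operator $A+\Lambda$ would have the eigenvalues $\pm i\omega$.

\section{Higher loops}\label{sec:loops}

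To all orders, the condition for scale invariance is
\begin{equation}\label{all}
\beta(G)+\cL_\xi G=0\,,\qquad \beta=\Ric+\sum_{j\geqslant1}k^{-j}\beta_j\,.
\end{equation}
We use only two properties of $\beta$. Each $\beta_j$ is a linear combination of contractions of Riemann tensors and their covariant derivatives, with $2j+2$ derivatives of the metric in total. On a product metric, $\beta$ is the sum of the $\beta$-functions of the two decoupled factors. Both properties hold in minimal subtraction for the bosonic and the $(1,1)$ model \cite{Friedan,AFM}. All series in $1/k$ are formal, and bounds on a series refer to each coefficient.

\subsection{Correcting the two factors}

\noindent\textbf{The cigar:} We solve $2\beta(\hat g_C)=\cL_U\hat g_C$ with
\begin{equation}
\hat g_C=\Big(1+\sum_{j\geqslant1}k^{-j}u_j\Big)g_C\,,\qquad U=\Big(2+\sum_{j\geqslant1}k^{-j}y_j\Big)t\,\partial_r\,.
\end{equation}
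Here $u_j$ and $y_j$ will be smooth even functions of $r$, with $u_j$, $y_j'$ and all their derivatives $\cO(e^{-r})$. Suppose this has been achieved below order $j$. At order $j$ the equation is
\begin{equation}
\big((A+4w)u_j+2wy_j\big)\,g_C+2t\,y_j'\,dr^2=f\,g_C+\tilde f\,dr^2\,.
\end{equation}
The right-hand side is a known smooth $O(2)$-invariant tensor with the same decay. Its smoothness implies $\tilde f(0)=0$. We set $y_j'=\tilde f/2t$ and fix the integration constant by $\int_C(f-2wy_j)=0$. By \eqref{FP}, the remaining equation integrates to
\begin{equation}
t\,w\,(c^2u_j)'=\int_0^r t\,(f-2wy_j)\,dr=\cO(e^{-r})\,.
\end{equation}
This gives a smooth $u_j=\cO(e^{-r})$ and closes the induction.

\medskip
\noindent\textbf{The Schwarzschild factor:} Let $\mathcal S^p$ denote the smooth invariant tensors on $N$ with $\nabla^lv=\cO(\rho^{-p-l})$ for all $l$. We solve $2\beta(\hat g_N)=\cL_Z\hat g_N$, where $\hat g_N=g_N+\sum_{j\geqslant1}k^{-j}v_j$ and $Z$ is the DeTurck vector of $\hat g_N$ relative to $g_N$.

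At order $j$ the equation is $\Lambda v_j=f_j$. If the earlier $v_i$ lie in $\mathcal S^{1/2}$, then $f_j\in\mathcal S^{5/2}$, since the curvature of $g_N$ lies in $\mathcal S^3$. Appendix~\ref{app} shows that $\Lambda$ maps $\mathcal S^{1/2}$ onto $\mathcal S^{5/2}$. Hence all the $v_j$ exist in $\mathcal S^{1/2}$. In particular $Z$, the curvature of $\hat g_N$ and the difference of the two connections lie in $\mathcal S^{3/2}$.

\subsection{Correcting the deformed model}

We first need the all-order version of \eqref{Echi}. For $\chi=\chi[\eta]$, apply $T_\chi$ separately over each point of $N$ and set
\begin{equation}
\hat G_\chi=T_\chi^*\hat g_C+\hat g_N\,,\qquad X_\chi=T_\chi^*U+\omega\,\partial_\theta+Z\,.
\end{equation}
Consider the error $-2\beta(\hat G_\chi)+\cL_{X_\chi}\hat G_\chi$. At each order it is a finite sum of products of two tensors. One is an $O(2)$-invariant tensor on $C$ that depends smoothly on the value of $\chi$. The other is a tensor on $N$ built from $\hat g_N$, its curvature, $Z$, $d\chi$ and their covariant derivatives.

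The terms without derivatives of $\chi$ cancel, because for constant $\chi$ we have a product of two solutions. Every other term contains a $\chi$-derivative of $T^*_\chi\hat g_C$ or of $T_\chi^*U$. Such a derivative is $\cO(e^{-r})$, since $T_\chi$ translates the asymptotic cylinder.

Now use \eqref{chi} and $\delta<1$. A term lies in $\cH^\infty$ if it contains a second or higher derivative of $\chi$, or two factors of $d\chi$, or $d\chi$ times an element of $\mathcal S^{3/2}$. In the remaining terms, the tensor on $N$ is built from $\hat g_N$ and a single $d\chi$. It has an odd number of free indices, and therefore exactly one. These terms add up to
\begin{equation}\label{bad}
e(r,\chi)\,\big(dr\otimes d\chi+d\chi\otimes dr\big)\,,
\end{equation}
where $e\,dr$ is a smooth one-form on $C$ of size $\cO(e^{-r})$.

We remove \eqref{bad} by changing the vector field to
\begin{equation}
\hat X_\chi=X_\chi+q\,\hat\nabla\chi\,,\qquad q(r,\chi)=\int_r^\infty e(r',\chi)\,dr'\,,
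\end{equation}
where $\hat\nabla\chi$ is the gradient with respect to $\hat g_N$. The mixed components of $\cL_{q\hat\nabla\chi}\hat G_\chi$ cancel \eqref{bad}. Its other components contain $\hat\nabla\hat\nabla\chi$ or two factors of $d\chi$, so they lie in $\cH^\infty$. At leading order, \eqref{twisted} gives $q=-2\partial_\chi\varphi$, and $\hat X_\chi$ reduces to $X+W(G_\chi)$.

Finally, define
\begin{equation}\label{hat}
G=\hat G_\chi+h\,,\qquad \xi=-\tfrac12\big(\hat X_\chi+W(G_\chi+h)-W(G_\chi)\big)\,.
\end{equation}
Then
\begin{equation}
-2\big(\beta(G)+\cL_\xi G\big)=F(\eta,h)+\sum_{j\geqslant1}k^{-j}F_j(\eta,h)\,,
\end{equation}
with $F$ as in \eqref{F}. Each $F_j$ is a smooth map from $\cB\cap(\cX\times\cH^\infty)$ to $\cH^\infty$. For $h=0$ this is what we have just shown, and every other term contains $h$ or one of its derivatives as a factor.

Insert $(\eta,h)=(\eta_\lambda,h_\lambda)+\sum_{j\geqslant1}k^{-j}(\eta_j,h_j)$. At order $j$, equation \eqref{all} becomes
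\begin{equation}
dF_\lambda(\eta_j,h_j)=J_j\,,
\end{equation}
where $J_j\in\cH^\infty$ is determined by the lower orders. Since $dF_\lambda$ is onto, there is a solution in $\cX\times\cH^{s+2}$. The term $dF_\lambda(\eta_j,0)$ lies in $\cH^\infty$, so \eqref{reg} gives $h_j\in\cH^\infty$. The recursion therefore continues to all orders, for one fixed range of $\lambda$.

Every coefficient of \eqref{hat} is then bounded with all its derivatives, which proves (C). The corrected model is still not conformal, because the leading order of the conformal invariance condition is \eqref{conf}.

\section{Conclusion and Outlook}\label{sec:end}

We have constructed $\sigma$-models with a smooth, complete, positive definite target space of bounded curvature that are scale invariant to all loop orders and are not conformal. The timelike directions of \cite{ISS,IS} and the singularities of \cite{PW} are thus not needed to separate the two symmetries. The ingredients are a relevant metric perturbation on one factor and a rotationally symmetric linear dilaton region on the other.

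Our all-order statement is perturbative, like the compact theorem of \cite{PW}. We have not addressed the convergence of the loop expansion or a non-perturbative definition of the models.

Several questions remain. The construction needs a Ricci-flat factor with a negative mode, so it does not reach $D=4$ or $D=5$. With an antisymmetric field one could try a compact factor instead, such as a marginally deformed $SU(2)$ WZW model perturbed by a relevant current bilinear. It would also be interesting to know whether a complete Riemannian example can be integrable, or can have the extended supersymmetry considered in \cite{PW}.

\appendix

\section{The Lichnerowicz operator of the Schwarzschild metric}\label{app}

We set $\rho_0=1$; eigenvalues scale as $\rho_0^{-2}$. The curvature operator of $N$ is diagonal in the natural orthonormal frame. With $i,j$ along the sphere, the sectional curvatures are
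\begin{equation}\label{sect}
K_{\tau\rho}=\frac{m(m-1)}{2\rho^{m+1}}\,,\qquad K_{\tau i}=K_{\rho i}=-\frac{m-1}{2\rho^{m+1}}\,,\qquad K_{ij}=\frac1{\rho^{m+1}}\,.
\end{equation}

\subsubsection*{The negative mode}

Let $g_S=\rho^2d\Omega^2_m$, and consider the smooth traceless tensor $v=a(\rho)\big(g_N-\frac{m+2}{m}g_S\big)$. We have $|\nabla g_S|^2=2mV/\rho^2$, $\Rm\,g_N=0$ and $\langle g_S,\Rm\,g_S\rangle=m(m-1)\rho^{-m-1}$. Therefore
\begin{equation}
\frac{(v,\Lambda v)}{(v,v)}=-\frac{\int_1^\infty\big[Va'^2+(m+2)(\rho^{-2}-m\rho^{-m-1})\,a^2\big]\rho^md\rho}{\int_1^\infty a^2\rho^md\rho}\,.
\end{equation}
For $a=\rho^{-m-1}$ this equals
\begin{equation}
(m+1)\left(\frac{2m^2+4m+1}{2(m+1)}-\frac{m^2+3m+3}{m+3}\right)=\frac{m(m+1)}{m+3}-\frac12\ \geqslant\ \frac7{10}\,,
\end{equation}
which proves \eqref{kappa}.

\subsubsection*{Solving $\Lambda v=f$}

A direct computation gives
\begin{equation}
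-\Delta_N\,\rho^{-1/2}=\tfrac12\big(m-\tfrac32\big)\rho^{-5/2}+\tfrac14\rho^{-m-3/2}\geqslant\tfrac14\rho^{-5/2}\,.
\end{equation}
Solve Dirichlet problems for $\Delta_N$ on an exhaustion of $N$, using $\rho^{-1/2}$ as a barrier together with Kato's inequality. This shows that for $|f|\leqslant\rho^{-5/2}$ the equation $\Delta_Nv=f$ has a unique decaying solution, and that $|v|\leqslant4\rho^{-1/2}$.

The curvature is $\cO(\rho^{-3})$. So $\Delta_N^{-1}\Rm$ is a compact operator on continuous invariant tensors with the norm $\sup\rho^{1/2}|v|$. Rescaled Schauder estimates on balls of radius comparable to $\rho$, with the $\tau$-circle unwrapped, show that a solution of $\Lambda v=f\in\mathcal S^{5/2}$ in this space lies in $\mathcal S^{1/2}$. By the Fredholm alternative, $\Lambda$ maps $\mathcal S^{1/2}$ onto $\mathcal S^{5/2}$ provided it has no kernel in $\mathcal S^{1/2}$.

Let $v$ be in that kernel. Its trace and divergence are harmonic and decay, so they vanish, and $v$ solves the linearised Einstein equations. By invariance $v$ is diagonal, with frame components $v_\tau$, $v_\rho$ and $v_S$ depending only on $\rho$. On $\rho>1$, the linearised Birkhoff theorem expresses $v$ as the sum of a radial diffeomorphism $\zeta\partial_\rho$, a change of mass $\delta V=b\rho^{1-m}$ and a rescaling of $\tau$:
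\begin{equation}
v_S=\frac{2\zeta}{\rho}\,,\qquad v_\tau=b_0+\frac{\zeta V'+b\rho^{1-m}}{V}\,,\qquad v_\rho=2\zeta'-\frac{\zeta V'+b\rho^{1-m}}{V}\,.
\end{equation}
Decay at infinity forces $b_0=0$. Tracelessness then gives $\zeta=\zeta_0\rho^{-m}$, and boundedness at $\rho=1$ gives $b=-(m-1)\zeta_0$. At $\rho=1$ we find $v_\tau=-(m+1)\zeta_0$ and $v_\rho=-(m-1)\zeta_0$. Smoothness requires these two values to agree. Hence $\zeta_0=0$ and $v=0$.

\end{document}
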